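\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\allowdisplaybreaks \numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bom}{{\boldsymbol\omega}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Monopoles and minimal surfaces]{On charge three monopoles and triply periodic minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth curves are spectral curves of $SU(2)$ BPS monopoles of charge three, assuming no symmetry. The Ercolani-Sinha constraints make such a curve a minimal surface in a flat $3$-torus. We prove that Hitchin's remaining constraint, that a real segment in the Jacobian avoid the theta divisor, holds precisely when the Ercolani-Sinha cycle is primitive and this surface is embedded. In general the surface bounds an immersed $3$-manifold whose sheets count the intersections with the theta divisor, and this proves a conjecture of Braden and Enolski. Conversely, every embedded triply periodic minimal surface of genus four with a point inversion preserving its sides comes from a monopole. These surfaces therefore form one connected five parameter family.
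\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An $SU(2)$ BPS monopole is a finite energy solution on $\RR^3$ of the Bogomolny equation $*F_A=D_A\Phi$, with $|\Phi|\to1$ at infinity. Hitchin \cite{Hit82,Hit83} showed that a monopole of charge $k$ is determined by an algebraic curve in $T\PP^1$, and he characterised the curves that occur. Such a curve is real, a certain line bundle $L^2$ is trivial on it, and the bundles $L^\lambda(k-2)$ have no sections on it for $0<\lambda<2$.

The last two constraints are not equally well understood. Ercolani and Sinha \cite{ES89}, and then Houghton, Manton and Rom\~ao \cite{HMR00}, turned the triviality of $L^2$ into equations for the periods of a $1$-cycle. The last constraint says that a real segment in the Jacobian misses the theta divisor. It forces the cycle to be primitive, and in charge two it says nothing more \cite{Hur83,HMR00}. From charge three onwards no replacement for it has been available. It has been checked by solving Nahm's equations, as in \cite{HMM95}, or by deforming a known monopole, as in \cite{BDE11}. That it is a real restriction was shown by Braden and Enolski. They found infinitely many curves
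\begin{equation}\label{becurve}
\eta^3+\chi(\zeta^6+b\zeta^3-1)=0
\end{equation}
satisfying all the other constraints \cite{BE06}, and of these only the tetrahedral ones give monopoles \cite{BE10}. They conjectured the number of intersections with the theta divisor for their curves, and asked for a general way of making such counts.

Here we treat all smooth curves of charge three. After a translation these take the form
\begin{equation}\label{curve}
\cC:\qquad P(\eta,\zeta)=\eta^3+a_2(\zeta)\eta+a_3(\zeta)=0,\qquad \deg a_r\le 2r,
\end{equation}
and have genus $4$. To $\cC$ we attach the multivalued map to $\RR^3$
\begin{equation}\label{weier}
X=2\re\int\bigl(1-\zeta^2,\ i(1+\zeta^2),\ -2\zeta\bigr)\,\frac{d\zeta}{\partial P/\partial\eta},
\end{equation}
and we let $\Gamma\subset\RR^3$ be its group of periods. This is the Weierstrass representation of a minimal surface with Gauss map $\zeta$. Our main result is the following.

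\begin{theorem}\label{main}
Let $\cC$ be a smooth real curve of the form \eqref{curve}.
\begin{enumerate}
\item $\Gamma$ is a lattice if and only if $L^\lambda$ is trivial on $\cC$ for some $\lambda>0$.
\item $\cC$ is the spectral curve of a monopole if and only if the least such $\lambda$ is $2$ and the minimal immersion $X:\cC\to\RR^3/\Gamma$ is an embedding.
\end{enumerate}
\end{theorem}

The condition on $\lambda$ only fixes the scale of $\eta$, so the obstruction to being a monopole is that the surface may cross itself. When it does we can still count. The constant in \eqref{weier} will be chosen in section 2, in a way that makes the origin a centre of symmetry.

\begin{theorem}\label{count}
Suppose that $2$ is the least $\lambda>0$ for which $L^\lambda$ is trivial on $\cC$. Then $X$ extends to an immersion $\phi:W\to\RR^3/\Gamma$ of a compact connected $3$-manifold with boundary $\cC$, namely the half \eqref{defW} of the real theta divisor. The segment $L^\lambda(1)$, $0<\lambda<2$, meets the theta divisor $2(d-1)$ times, counted with multiplicity, where $d=\#\phi^{-1}(0)$.
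\end{theorem}

For curves with a threefold axis $d$ is the index of an explicit sublattice (Proposition \ref{cyclic}). The curves \eqref{becurve} of Braden and Enolski are labelled by coprime integers $(m,n)$ with $(m+n)(2n-m)>0$, and we obtain their conjecture.

\begin{theorem}\label{beconj}
For the curve \eqref{becurve} with label $(m,n)$, the segment $L^\lambda(1)$, $0<\lambda<2$, meets the theta divisor in exactly $2(|n|-1)$ points, all transversally.
\end{theorem}

Theorem \ref{main} may also be read in the other direction. By a \emph{triply periodic minimal surface} we mean a connected, non-planar, properly embedded minimal surface in $\RR^3$ invariant under a lattice of translations. It has two sides. Its genus is that of its quotient by all the translations that preserve the surface and each side. We call it \emph{central} if some point inversion preserves the surface and each side.

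\begin{theorem}\label{family}
The map \eqref{weier} gives a bijection between
\begin{itemize}
\item centred charge three monopoles with smooth spectral curve, up to the inversion $x\mapsto-x$ of $\RR^3$, and
\item central triply periodic minimal surfaces of genus $4$, up to translation and dilation.
\end{itemize}
These monopoles form a connected, dense open subset of the $8$-dimensional moduli space. Hence, up to similarity, these surfaces form a single connected five parameter family.
\end{theorem}

This is an analogue in genus $4$ of the five parameter family that Meeks found in genus $3$ \cite{Mee90}. Meeks also showed that a minimal surface of genus $4$ in a flat $3$-torus is never hyperelliptic, and trigonal minimal surfaces were studied by Shoda \cite{Sho07}. The embedded examples previously known in genus $4$ come from large symmetry groups \cite{Sch70,Kar89,FWYY18} or lie near degenerate limits \cite{Tra08}. The family of Theorem \ref{family} contains Schoen's surfaces I-WP, H$'$-T and S$'$-S$''$, and I-WP corresponds to the tetrahedral monopole. A different minimal surface, with ends and branch points, is attached to a curve in $T\PP^1$ in \cite{Hit82}; it was studied for monopoles by Small \cite{Sma02} and plays no part here.

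The paper is arranged as follows. Section 2 recalls Hitchin's constraints and places the minimal surface inside the real Jacobian. In section 3 we show that this surface is the fold of the real theta divisor under projection along Nahm's flow, and we prove an inequality for the theta function. Section 4 contains the proofs of Theorems \ref{main} and \ref{count}. Cyclic curves are treated in section 5 and Theorem \ref{family} in section 6. Section 7 discusses what is left open. Two calculations are deferred to appendices.

\section{The Spectral Curve and its Constraints}

\subsection{Hitchin Data}
We use the usual coordinates $(\zeta,\eta)$ on $T\PP^1$, the space of oriented lines in $\RR^3$. Reversal of orientation is the fixed point free involution
$$\tau(\zeta,\eta)=(-1/\bar\zeta,\,-\bar\eta/\bar\zeta^2).$$
The lines through $x\in\RR^3$ are those with $\eta=x(\zeta)$, where
$$x(\zeta)=(x_1+ix_2)-2x_3\zeta-(x_1-ix_2)\zeta^2 .$$
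For $x\ne0$ this quadratic has two antipodal zeros. The line bundle $L^\lambda(j)$ has transition function $\zeta^j\exp(-\lambda\eta/\zeta)$. By Hitchin's theorem \cite{Hit83}, a curve \eqref{curve} without multiple components is the spectral curve of a monopole, which it then determines, if and only if it satisfies:
\begin{description}
\item[H1] $\tau(\cC)=\cC$.
\item[H2] $L^2$ is trivial on $\cC$, and $L(2)$ is real.
\item[H3] $H^0(\cC,L^\lambda(1))=0$ for $0<\lambda<2$.
\end{description}
In charge three the second half of \textbf{H2} is automatic. Indeed, a trivialisation of $L^2$ gives $L(2)$ either a real or a quaternionic structure. A quaternionic structure would make $h^0$ and $h^1$ even, whereas $h^0-h^1=3$.

\subsection{The curve and its real Jacobian}
From now on $\cC$ is smooth and satisfies \textbf{H1}. Write $P_\eta=\partial P/\partial\eta$. The form $d\zeta/P_\eta$ identifies the canonical bundle $K$ with $\cO(2)$, and a basis of holomorphic differentials is $\bom=(\omega_0,\dots,\omega_3)$, where
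\begin{equation}\label{diffs}
\omega_0=\frac{\eta\,d\zeta}{P_\eta},\qquad
(\omega_1,\omega_2,\omega_3)=\bigl(1-\zeta^2,\ i(1+\zeta^2),\ -2\zeta\bigr)\frac{d\zeta}{P_\eta}.
\end{equation}
Direct substitution gives
\begin{equation}\label{realdiffs}
\tau^*\bom=-\overline{\bom},\qquad \omega_1^2+\omega_2^2+\omega_3^2=0.
\end{equation}
The canonical map embeds $\cC$ in a quadric cone, and this cone is the only quadric containing it. So $\cC$ is not hyperelliptic, and $\cO(1)$ is its only line bundle of degree $3$ with two independent sections. The divisors of $\cO(1)$ are the fibres of $\zeta$. We write $E_p$ for the fibre through $p$.

Let $\Pi\subset\CC^4$ be the period lattice of $\bom$, and $e_0,\dots,e_3$ the standard basis. We identify line bundles and divisor classes of degree zero with points of $\Jac(\cC)=\CC^4/\Pi$. By \eqref{realdiffs}, $\Pi$ is stable under complex conjugation, and conjugation acts on divisor classes by $D\mapsto-\tau D$.

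\begin{lemma}\label{realjac}
\hfill
\begin{enumerate}
\item The fixed set of conjugation in $\Jac(\cC)$ is the connected torus $\TT^4=\RR^4/\Lambda$, where $\Lambda=\Pi\cap\RR^4=2\re\Pi$.
\item $L^\lambda$ is the point $\lambda e_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient $\cC/\tau$ is a closed non-orientable surface of Euler characteristic $-3$, that is, a surface of genus $2$ with one cross-cap. Hence $\cC$ is the union of two surfaces of genus $2$ that meet in a circle and are exchanged by $\tau$. If $\Pi_0$ is the group of periods of cycles in one of them, then
\begin{equation}\label{halves}
\Pi=\Pi_0\oplus\overline{\Pi}_0,\qquad \gamma\cdot\bar\gamma=0\quad(\gamma\in\Pi_0),
\end{equation}
the dot being the intersection form. So $\Jac(\cC)$ is a product of two real tori exchanged by conjugation, and (1) follows.

By the reciprocity law, a bundle with transition function $e^{-h}$ over the circle $|\zeta|=r$ is the point $\frac1{2\pi i}\oint h\,\bom$, the integral being over the preimage of the circle. The sum of $\eta^j/P_\eta$ over a fibre is $0,0,1,0$ for $j=0,1,2,3$. Hence
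\begin{equation}\label{residues}
\frac1{2\pi i}\oint\frac\eta\zeta\,\bom=e_0,\qquad
\frac1{2\pi i}\oint\frac{\eta^2}{\zeta^2}\,\bom=-2e_3,
\end{equation}
and the first of these gives (2).
\end{proof}

Part (2) is the form of the Ercolani-Sinha constraints given in \cite{HMR00}: $L^2$ is trivial exactly when some cycle has period vector $-2e_0$. This cycle is primitive exactly when $L^\lambda$ is nontrivial for $0<\lambda<2$.

\subsection{The minimal surface}
Write the points of $\RR^4$ as $(t,y)$, with $t\in\RR$ the coordinate along $e_0$ and $y\in\RR^3$. The class $p-\tau p$ is fixed by conjugation, so we have a map
$$A:\cC\to\TT^4,\qquad A(p)=p-\tau p,\qquad dA=2\re\bom .$$
It never takes the value $0$. It is also injective: if $A(p)=A(q)$ then $p+\tau q\sim q+\tau p$, these divisors are equal because $\cC$ is not hyperelliptic, and so $p=q$. The forms $\omega_1,\omega_2,\omega_3$ have no common zero and satisfy \eqref{realdiffs}. Therefore the $y$-component of $A$, which is \eqref{weier}, is locally a conformal minimal immersion with Gauss map $\zeta$. In particular
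$$\Sigma=A(\cC)$$
is an embedded surface in $\TT^4\setminus\{0\}$, nowhere tangent to $e_0$.

By Lemma \ref{realjac}, $\Gamma$ is the projection of $\Lambda$ to $\RR^3$. It is finitely generated and spans $\RR^3$, so it is a lattice exactly when its rank is $3$, that is, when $\Lambda$ contains a nonzero multiple of $e_0$. This proves part (1) of Theorem \ref{main}. In this case the lines parallel to $e_0$ close up, and they are the fibres of a projection
$$\mathrm{pr}:\TT^4\to\TT^3:=\RR^3/\Gamma .$$
We fix the constant in \eqref{weier} by setting $X=\mathrm{pr}\circ A$. Then $X\circ\tau=-X$.

\section{The real theta divisor}

Let $\Theta\subset\Jac(\cC)$ be the divisor of those $F$ for which $F(1)$ has a section. The next lemma is proved in Appendix A.

\begin{lemma}\label{realtheta}
The pull-back of $\Theta$ to $\CC^4$ is the divisor of an even entire function $\vartheta$ that is real on $\RR^4$ and periodic under $\Lambda$.
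\end{lemma}

Thus $\vartheta$ is a real function on $\TT^4$, with zero set $\Theta_\RR=\Theta\cap\TT^4$. Condition \textbf{H3} says that $\vartheta(\lambda e_0)\ne0$ for $0<\lambda<2$.

We use the following classical facts \cite[Ch.~VI]{ACGH85}. The multiplicity of $\Theta$ at $F$ is $h^0(F(1))$, so $\Theta$ has a double point at $0$ and is smooth elsewhere. For $F\in\Theta\setminus\{0\}$ let $D_F$ be the unique effective divisor of $F(1)$. Then $F\mapsto D_F$ is an isomorphism from $\Theta\setminus\{0\}$ to the space of effective divisors of degree $3$ other than fibres, and $D_F$ approaches the set of fibres as $F\to0$. Finally, the differential $\sum_j\partial_j\vartheta(F)\,\omega_j$ has divisor $D_F+D_{-F}$.

A point $F\in\Theta\setminus\{0\}$ is fixed by conjugation exactly when $D_F+\tau D_F$ is a canonical divisor, and then $D_{-F}=\tau D_F$. Consequently, for $F\in\Theta_\RR\setminus\{0\}$,
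\begin{equation}\label{gauss}
D_F+\tau D_F\quad\text{is the divisor of}\quad \vartheta_t\,\eta+(\nabla_y\vartheta)(\zeta),
\end{equation}
where the derivatives are taken at $F$.

We begin with the double point. For the curves \eqref{becurve} the fourth order vanishing along $e_0$ was found in \cite{BE10}.

\begin{lemma}\label{cusp}
Put $r=|t|+|y|^{1/2}$. After multiplying $\vartheta$ by a nonzero real constant, we have near the origin
$$\vartheta=t^4-|y|^2+O(r^5),\qquad \vartheta_t=4t^3+O(r^4),\qquad \nabla_y\vartheta=-2y+O(r^3).$$
\end{lemma}

\begin{proof}
The divisor $E_q-q+p$ is effective, so $p-q\in\Theta$ for all $p,q$. Letting $q\to p$, we see that the quadratic part of $\vartheta$ vanishes on the canonical curve. It is nonzero, so by \eqref{realdiffs} we may normalise it to be $-|y|^2$. As $\vartheta$ is even, its other Taylor monomials are a multiple $\kappa t^4$ of $t^4$ and monomials of weight at least $5$, where $t$ has weight $1$ and $y$ has weight $2$.

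For small $s$ let $D_s$ be the divisor of $\zeta-s\eta$ over a small disc about $\zeta=0$. Then $D_s-D_0$ lies in $\Theta$ and has transition function $1-s\eta/\zeta$. By \eqref{residues} it is the point
$$-\frac1{2\pi i}\oint\log\Bigl(1-\frac{s\eta}\zeta\Bigr)\bom=s\,e_0-s^2e_3+O(s^3).$$
Substituting this in $\vartheta=0$ gives $\kappa=1$.
\end{proof}

We keep this normalisation. Next we find where Nahm's flow, which has direction $e_0$, is tangent to $\Theta_\RR$.

\begin{lemma}\label{fold}
The common zeros of $\vartheta$ and $\vartheta_t$ in $\TT^4$ are the origin and the points of $\Sigma$. On $\Sigma$ we have $\nabla_y\vartheta\ne0$ and $\vartheta_{tt}\ne0$.
\end{lemma}

\begin{proof}
Let $F\in\Theta_\RR\setminus\{0\}$. By \eqref{gauss}, $\vartheta_t(F)=0$ exactly when $D_F+\tau D_F$ is the sum of two antipodal fibres. Since $D_F$ is not a fibre, it then has two points over one value $\zeta_0$ and one point $p$ over the antipode. So $D_F=E_{\tau p}-\tau p+p$ and $F=A(p)$. Conversely, each $A(p)$ lies in $\Theta_\RR$ and has a divisor of this form. As $\Theta$ is smooth at $A(p)$, we have $\nabla_y\vartheta\neq0$ there.

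We claim that the restriction of $\partial_0\vartheta$ to $\Theta$ has nonzero differential at $A(p)$. For $F'\in\Theta$ near $A(p)$ write $D_{F'}=p_1+p_2+p_3$, with $p_3$ near $p$. The evaluation map $H^0(K)\to K|_{D_{F'}}$ is a $3\times4$ matrix of rank $3$ depending holomorphically on $F'$. Its kernel is spanned by the gradient of $\vartheta$, and also by the vector of its signed $3\times3$ minors. So, up to a unit, $\partial_0\vartheta$ is the minor formed from $\omega_1,\omega_2,\omega_3$. Choose an affine coordinate $\zeta$ that is finite on both fibres. This minor is then the Vandermonde determinant of $1,\zeta,\zeta^2$ on $D_{F'}$, and the factors involving $p_3$ are units. There are two cases.

If the two points of $D_{A(p)}$ over $\zeta_0$ are distinct, the remaining factor is $\zeta(p_1)-\zeta(p_2)$. A fibre has degree $3$, so one of the two points is unramified, and the factor has nonzero differential.

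If they coincide, take a local coordinate $z$ with $\zeta-\zeta_0=z^2$ or $z^3$. The remaining factor is $(\zeta(p_1)-\zeta(p_2))/(z_1-z_2)$, which equals $z_1+z_2$ or $(z_1+z_2)^2-z_1z_2$. Since $z_1+z_2$ and $z_1z_2$ are local coordinates on the space of divisors, the differential is again nonzero. This proves the claim.

The tangent space of $\Theta$ at $A(p)$ is the complexification of that of $\Theta_\RR$. The latter is the sum of the tangent plane of $\Sigma$ and $\RR e_0$. Since $\vartheta_t$ vanishes along $\Sigma$, its derivative in the direction $e_0$ cannot vanish.
\end{proof}

The theta function is positive on the $t$-axis near the origin. On differences of points of $\Sigma$ it has the opposite sign.

\begin{lemma}\label{sign}
For all $p,q\in\cC$ we have $\vartheta\bigl(A(p)-A(q)\bigr)\le0$.
\end{lemma}

\begin{proof}
Let $U\subset\cC\times\cC$ be the set where $\zeta(q)$ is neither $\zeta(p)$ nor its antipode. Its complement has real codimension $2$, so $U$ is connected and dense. For $(p,q)\in U$ put $G=p+\tau q$ and $G'=\tau p+q$, so that $A(p)-A(q)=G-G'$. These divisors are disjoint, and neither is contained in a fibre. By Riemann-Roch,
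$$h^0(\cO(1)(G))=2+h^0(\cO(1)(-G))=2,$$
so every effective divisor of $\cO(1)(G)$ is the sum of $G$ and a fibre. None of these contains $G'$. Hence $G-G'\notin\Theta$, and $\vartheta(A(p)-A(q))$ has constant sign on $U$.

Let $q$ approach $p$ along a smooth path with parameter $s$. As $\Sigma$ is not tangent to $e_0$, the $y$-component of $A(p)-A(q)$ is $sy_0+O(s^2)$ with $y_0\neq0$. Then $\vartheta=-s^2|y_0|^2+O(s^3)$, so the sign is negative.
\end{proof}

\section{The Embedding Question}

In this section we assume that $2$ is the least $\lambda>0$ for which $L^\lambda$ is trivial. Let $\Theta^\pm$ be the subsets of $\Theta_\RR$ on which $\pm\vartheta_t>0$. Since $\vartheta_t$ is odd, $\Theta^-=-\Theta^+$. Define
\begin{equation}\label{defW}
W=\{\vartheta=0,\ \vartheta_t\ge0\}=\Theta^+\cup\Sigma\cup\{0\},\qquad \phi=\mathrm{pr}|_W .
\end{equation}

\begin{proposition}\label{manifold}
$W$ is a compact $3$-manifold with boundary $\Sigma$. The map $\phi$ is a local homeomorphism in the interior. It takes a neighbourhood of $A(p)$ homeomorphically onto one closed side of a small piece of the minimal surface at $X(p)$.
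\end{proposition}

\begin{proof}
On $\Theta^+$ this is the implicit function theorem.

Near a point of $\Sigma$, Lemma \ref{fold} and the Morse lemma with parameters give $\vartheta=\epsilon\,(s^2-\psi(y))$. Here $\epsilon=\pm1$, $\partial s/\partial t>0$ and $d\psi\neq0$. Then $W$ is given by $s=\epsilon\sqrt{\psi(y)}$. It projects homeomorphically onto $\{\psi\ge0\}$, and $\Sigma$ corresponds to $\{\psi=0\}$.

Near the origin, Lemma \ref{cusp} shows that the zeros of $\vartheta$ other than $0$ satisfy $|y|=t^2(1+O(t))$, and that at these zeros $\vartheta_t$ has the sign of $t$. Fix a small $\delta>0$. For sufficiently small $y\neq0$ we have $\vartheta(0,y)<0<\vartheta(\delta,y)$. So there is exactly one zero with $0<t<\delta$, and it tends to $0$ with $y$. Thus near the origin $W$ is the graph of a continuous function of $y$.
\end{proof}

We give $W$ the smooth structure and flat metric pulled back by $\phi$. Then $\phi$ is a local isometry, and $\partial W$ is a minimal surface that $A$ identifies with $\cC$.

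\begin{proposition}\label{connected}
$W$ is connected.
\end{proposition}

\begin{proof}
As $\Sigma$ is connected, it is enough to exclude a component $W'$ disjoint from $\Sigma$. For such a component $V=W'\setminus\{0\}$ is a nonempty open subset of $\Theta^+$. For $F\in V$ put $x(F)=-\nabla_y\vartheta/\vartheta_t$. By \eqref{gauss}, $D_F+\tau D_F$ is the divisor of $\eta-x(F)(\zeta)$; it consists of the spectral lines through $x(F)$. Lemma \ref{cusp} shows that $|x(F)|\to\infty$ as $F\to0$ in $V$. Since $W'$ is compact, $x:V\to\RR^3$ is proper. Consider
$$I=\{(p,x)\in\cC\times\RR^3:\ \eta(p)=x(\zeta(p))\},\qquad I'=\{(p,x(F)):\ F\in V,\ p\in D_F\}.$$
The set $I$ is a bundle of real affine lines over $\cC$, so it is connected. The subset $I'$ is nonempty, and it is closed by properness.

It is also open. Let $(p',x')\in I$ be close to $(p,x(F))\in I'$. The divisor of $\eta-x'(\zeta)$ is $\tau$-invariant and close to $D_F+\tau D_F$. As $\tau$ has no fixed points, it can be written as $D'+\tau D'$ with $D'$ close to $D_F$ and $p'\in D'$. (If $D_F$ has multiplicities $j$ and $j'$ at $q$ and $\tau q$, take $j$ of the $j+j'$ points near $q$, and the images under $\tau$ of the others.) Then $D'=D_{F'}$ for some $F'\in\Theta_\RR$ close to $F$. So $F'\in V$ and $x(F')=x'$. We conclude that $I'=I$.

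Now take $(p_j,x_j)\in I$ with $|x_j|\to\infty$. The points $(\tau p_j,x_j)$ also lie in $I$. So there are $F_j,F_j'\in V$ with
$$x(F_j)=x(F'_j)=x_j,\qquad p_j\in D_{F_j},\qquad \tau p_j\in D_{F_j'} .$$
Both sequences tend to $0$, because $x$ is bounded on compact subsets of $V$. For large $j$, therefore, all of $D_{F_j}$ lies over a small neighbourhood of $\zeta(p_j)$, and all of $D_{F'_j}$ over a small neighbourhood of its antipode. Since $D_{F_j}+\tau D_{F_j}=D_{F'_j}+\tau D_{F'_j}$, this forces $D_{F'_j}=\tau D_{F_j}$. Then $F_j'=-F_j$ lies in $\Theta^-$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
The first statement is contained in Propositions \ref{manifold} and \ref{connected}. Restrict $\vartheta$ to the circle $\mathrm{pr}^{-1}(0)=\{\lambda e_0:\ 0\le\lambda<2\}$. By Lemmas \ref{cusp} and \ref{fold} it has a zero of order $4$ at the origin, double zeros at points of $\Sigma$, and simple zeros at points of $\Theta^\pm$. The sign changes only at the simple zeros, so the circle meets $\Theta^+$ and $\Theta^-$ equally often. The number of zeros other than the origin, with multiplicity, is therefore twice the number of points of $\Theta^+\cup\Sigma$ on the circle. The latter number is $d-1$.
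\end{proof}

The next step is an argument of the kind introduced by Frankel \cite{Fra66}.

\begin{proposition}\label{injective}
If $X$ is an embedding, then $\phi$ is injective.
\end{proposition}

\begin{proof}
Let $S=X(\cC)$ and $S'=\phi^{-1}(S)\setminus\partial W$. As $S$ is embedded, Proposition \ref{manifold} shows that $S'$ avoids a neighbourhood of $\partial W$. So $S'$ is a compact minimal surface in the interior of $W$.

Suppose $S'$ is nonempty. Since $W$ is connected there is a shortest path from $\partial W$ to $S'$, of length $\delta>0$. It is a straight segment perpendicular to both surfaces. Develop a thin tube around it into $\RR^3$. The two surfaces become graphs of solutions $u_0,u_1$ of the minimal surface equation over a small disc, and $u_1-u_0\ge\delta$ with equality at the centre. By the strong maximum principle $u_1-u_0\equiv\delta$. All the nearby parallel segments are then shortest paths too, so they are perpendicular to $\partial W$ and $u_0$ is constant. This is impossible, since the Gauss map $\zeta$ is not constant.

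Hence $\phi^{-1}(S)=\partial W$. The interior of $W$ is connected, and $\phi$ is a proper local homeomorphism from it to $\TT^3\setminus S$. So it is a finite covering of one component. The point $X(p)$ has the single preimage $A(p)$, near which $\phi$ is injective. By compactness, points close to $X(p)$ have at most one preimage, and the covering has degree one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) was proved in section 2. Suppose that the least $\lambda$ is $2$ and that $X$ is an embedding. Then \textbf{H1} and \textbf{H2} hold, and $d=1$ by Proposition \ref{injective}. Theorem \ref{count} now gives \textbf{H3}, so $\cC$ is a spectral curve.

Conversely, let $\cC$ be a spectral curve. Then $L^2$ is trivial, and no $L^\lambda$ with $0<\lambda<2$ is trivial because $\cO(1)$ has sections. The function $\vartheta(\lambda e_0)$ is positive for small $\lambda>0$ by Lemma \ref{cusp}, and so on all of $(0,2)$ by \textbf{H3}. If $X(p)=X(q)$, then $A(p)-A(q)=\lambda e_0$ for some $\lambda\in[0,2)$. Lemma \ref{sign} forces $\lambda=0$, and then $p=q$ because $A$ is injective. So the immersion $X$ is an embedding.
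\end{proof}

\noindent{\bf Remark:} For a monopole, $\phi$ identifies $W$ with the closed side of the surface that contains the origin. The count in the proof of Theorem \ref{count} applies to every circle of Nahm's flow. A circle other than the central one crosses the theta divisor twice, touches it once, or misses it, according as it lies over the inside of the surface, the surface itself, or the outside.

\section{Cyclic curves}

We now compute $d$ for the smooth curves
\begin{equation}\label{cyccurve}
\eta^3+\alpha\eta\zeta^2+\beta\zeta^6+\gamma\zeta^3-\beta=0,\qquad \alpha,\beta,\gamma\in\RR,
\end{equation}
which were studied in \cite{HMM95,BDE11}. Smoothness forces $\beta\neq0$. With $\rho=e^{2\pi i/3}$, the automorphism $\sigma(\zeta,\eta)=(\rho\zeta,\rho\eta)$ then acts freely and commutes with $\tau$. The quotient map $\pi:\cC\to\cC'$ is given by $\xi=\eta/\zeta$ and $\nu=\beta(\zeta^3+\zeta^{-3})$. Here $\cC'$ is the genus $2$ curve
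$$\nu^2=(\xi^3+\alpha\xi+\gamma)^2+4\beta^2,$$
with two points $\infty_\pm$ at infinity. Differentiating \eqref{cyccurve} gives
\begin{equation}\label{pullback}
3(\omega_0,\omega_3)=\pi^*\Omega,\qquad \Omega=(-\xi,\,2)\,\frac{d\xi}{\nu}.
\end{equation}
Let $\Pi'\subset\CC^2$ be the group of integrals of $\Omega$ over chains whose boundary is supported at $\infty_\pm$. Put
$$\Lambda'=\Pi'\cap\RR^2,\qquad \boldsymbol v=\int_{-\infty}^{\infty}\Omega\in\Lambda',$$
the last integral being along the real axis with $\nu>0$.

\begin{proposition}\label{cyclic}
The group $\Lambda'$ is a lattice in $\RR^2$, and $L^\lambda$ is trivial on \eqref{cyccurve} if and only if $(\lambda,0)\in\Lambda'$. If $(2,0)$ is a primitive vector of $\Lambda'$, then the zeros of $\vartheta(\lambda e_0)$ in $(0,2)$ are simple, and $d$ is the index of $\ZZ(2,0)+\ZZ\boldsymbol v$ in $\Lambda'$. In particular, \eqref{cyccurve} is the spectral curve of a monopole if and only if $(2,0)$ and $\boldsymbol v$ form a basis of $\Lambda'$.
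\end{proposition}

\begin{proof}
The map $\sigma$ acts on $\CC^4$ by fixing $e_0$ and $e_3$ and rotating the plane of $e_1,e_2$. We identify its fixed subspace with $\CC^2$. By \eqref{pullback}, the inclusion $\CC^2\subset\CC^4$ induces $\pi^*:\Jac(\cC')\to\Jac(\cC)$. For an unramified cyclic triple cover the kernel of $\pi^*$ has order $3$. Here it is generated by $\infty_+-\infty_-$, whose pull-back is the divisor of $\zeta^{\pm1}$. Therefore $\Pi\cap\CC^2=\Pi'$ and $\Lambda\cap\RR^2=\Lambda'$. This group has rank $2$ since it contains $(1+\sigma+\sigma^2)\Lambda$, and the first assertion follows from Lemma \ref{realjac}.

Suppose that $(2,0)$ is primitive. Let $\TT^2=\RR^2/\Lambda'\subset\TT^4$, and let $Z=\mathrm{pr}(\TT^2)$. This is a circle through the origin, and $\mathrm{pr}^{-1}(Z)=\TT^2$. The map $A$ is injective and commutes with $\sigma$, so $\sigma$ fixes no point of $\Sigma$. Hence $\Sigma$ misses $\TT^2$. It follows that the zeros in question are simple, and that $W\cap\TT^2\to Z$ is a covering of degree $d$.

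Let $F\ne0$ be a point of $\Theta_\RR\cap\TT^2$. Then $D_F$ is $\sigma$-invariant. By \eqref{gauss}, $D_F+\tau D_F$ is the divisor of $\eta-\xi\zeta$ for some real $\xi$. So $D_F$ is the preimage of one of the two points $(\xi,\pm|\nu|)$ of $\cC'$.

Conversely, for real $\xi$ these two preimages are exchanged by $\tau$ and are not fibres. They define points $F_\pm(\xi)$ of $\Theta^+\cup\Theta^-$, with $F_-=-F_+$. The preimages of $\infty_\pm$ are fibres, so $F_\pm(\xi)=\pm\int_{-\infty}^\xi\Omega$. Together with $0$, each of the arcs $F_\pm$ is thus a simple closed curve in $\TT^2$, of class $\pm\boldsymbol v$. One arc lies in $\Theta^+$ and the other in $\Theta^-$.

So $W\cap\TT^2$ is a single circle of class $\pm\boldsymbol v$. Its degree over $Z$ is the index of $\ZZ\boldsymbol v$ in $H_1(Z)=\Lambda'/\ZZ(2,0)$. The last assertion now follows from Theorem \ref{count}.
\end{proof}

The curves \eqref{becurve} are those with $\alpha=0$, $\beta=\chi$ and $\gamma=\chi b$. Put $f(u)={}_2F_1(\frac13,\frac23;1;u)$. The curve with label $(m,n)$ is defined in \cite{BE06,BE10} by
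\begin{equation}\label{label}
\frac{f(u)}{f(1-u)}=\frac{2n-m}{m+n},\qquad b=\frac{1-2u}{\sqrt{u(1-u)}},\qquad
|\chi|^{1/3}=\frac{2\pi}{3\sqrt3}\,\frac{|m+n|\,f(u)}{(b^2+4)^{1/6}},
\end{equation}
with $0<u<1$. The sign of $\chi$ is changed by $\eta\mapsto-\eta$. This replaces $L^\lambda$ by $L^{-\lambda}$ and does not affect the count, so we take $\chi>0$. The periods are evaluated in Appendix B, with the following result.

\begin{lemma}\label{lattice}
For the curve with label $(m,n)$ there is an isomorphism $\Lambda'\cong\ZZ^2$ taking $\boldsymbol v$ to $(1,0)$ and $(2,0)$ to $\pm(m,n)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{beconj}]
As $m$ and $n$ are coprime, $(2,0)$ is primitive. By Proposition \ref{cyclic} and Lemma \ref{lattice} the zeros are simple and $d=|n|$. Theorem \ref{count} gives $2(|n|-1)$ zeros.
\end{proof}

\noindent{\bf Remark:} The conjecture is stated in \cite{BE10} for a product of three elliptic functions, whose zeros on the segment are shown there to be those of the theta function. The labels with $|n|=1$ are $\pm(0,1)$ and $\pm(1,1)$. These are the tetrahedral curves, so the main theorem of \cite{BE10} is a special case.

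\section{The family of minimal surfaces}

Let $M_3$ be the moduli space of framed charge three monopoles, not necessarily centred. We use the theorem of Donaldson \cite{Don84} in the form given by Hurtubise \cite{Hur85}; see also \cite{AH88}. The space $M_3$ is a manifold of dimension $12$, on which the coefficients of the spectral curve are smooth functions. A choice of direction $\zeta_0$ gives a diffeomorphism from $M_3$ to the space of pairs of coprime polynomials $p(\eta),q(\eta)$, with $q$ monic of degree $3$ and $\deg p<3$. Under this diffeomorphism $q(\eta)=P(\eta,\zeta_0)$. In particular $M_3$ is connected. The $8$-dimensional moduli space of Theorem \ref{family} is its quotient by the free action of translations and of the circle of framings.

\begin{lemma}\label{generic}
The monopoles with smooth spectral curve form a connected, dense open subset of $M_3$.
\end{lemma}

\begin{proof}
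Openness is clear. Write $P_\mu$ for the polynomial of $\mu\in M_3$, and fix $z\in T\PP^1$. Taking $\zeta_0$ to be the direction of $z$, we see that $\mu\mapsto P_\mu(z)$ is a submersion from $M_3$ to $\CC$. Hence
$$\mathcal I=\{(\mu,z):\ P_\mu(z)=0\}\subset M_3\times T\PP^1$$
is a submanifold. Its projection to $M_3$ is a submersion at $(\mu,z)$ when $z$ is a smooth point of the curve. When $z$ is singular, the image of the differential is the space of tangent vectors with $\dot P(z)=0$, which has real codimension $2$.

So the monopoles with smooth curve are the regular values of this projection, and they are dense by Sard's theorem. Any two of them are joined by a path in $M_3$, which we may take transverse to the projection. A path cannot be transverse at a point where the differential has corank $2$. It therefore consists of regular values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
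Let $\cC$ be the smooth spectral curve of a centred monopole, and let $S\subset\RR^3$ be the preimage of $X(\cC)$. It is embedded by Theorem \ref{main}, and connected because $\Gamma$ is the group of periods. By Proposition \ref{injective} one of its sides is the preimage of the interior of $\phi(W)$. This side contains the origin. So both $\Gamma$ and the inversion $y\mapsto-y$ preserve $S$ and each side.

A larger lattice with this property would act freely on $\cC$ and preserve the Gauss map, which has degree $3$. The quotient would have genus $2$ and a map of degree $1$ to the sphere, which is impossible. So $S$ is central of genus $4$. Inversion of the monopole replaces $\eta$ by $-\eta$ and leaves \eqref{weier} unchanged.

Conversely, let $S$ be central of genus $4$, and let $\cC$ be its quotient by the translations preserving $S$ and each side. Choose a unit normal, and the complex structure for which the Gauss map $\zeta$ is holomorphic. Write $\cO(1)$ for the pull-back by $\zeta$ of the hyperplane bundle. The Weierstrass representation reads
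$$dX=2\re\bigl[(1-\zeta^2,\,i(1+\zeta^2),\,-2\zeta)\,\varpi\bigr],$$
where $\varpi$ trivialises $K\otimes\cO(-2)$. In particular $\zeta$ has degree $3$. As $\zeta$ is a ratio of holomorphic differentials and has odd degree, $\cC$ is not hyperelliptic.

The inversion induces an involution $\tau$ of $\cC$ with $\tau^*dX=-dX$. Two inversions preserving the sides differ by a translation preserving the sides, so $\tau$ is unique. It reverses the normal, so $\zeta\circ\tau=-1/\bar\zeta$ and $\tau$ is antiholomorphic.

The space $H^0(\cC,\cO(2))$ has dimension $4$. The sections whose sum over each fibre of $\zeta$ vanishes form a line, complementary to the span of $1,\zeta,\zeta^2$. This line is preserved by the antilinear involution $s\mapsto-\zeta^2\,\overline{s\circ\tau}$. It therefore contains a fixed vector $\eta\neq0$, unique up to a real factor. The canonical map is an embedding and factors through $(\zeta,\eta)$. So $(\zeta,\eta)$ embeds $\cC$ in $T\PP^1$ as a smooth real curve of the form \eqref{curve}.

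Both $\varpi$ and $d\zeta/P_\eta$ trivialise $K\otimes\cO(-2)$, so their ratio is constant. It is real, by \eqref{realdiffs} and $\tau^*dX=-dX$. Thus $S$ is given by \eqref{weier} up to translation and dilation. As $S$ is connected, the group of periods is the lattice by which we divided. By Theorem \ref{main}(1), some $L^\lambda$ with $\lambda>0$ is trivial. Multiplying $\eta$ by a real number $c$ divides the least such $\lambda$ by $|c|$, so it equals $2$ for exactly two choices $\pm\eta$. For these $\cC$ is a spectral curve, by Theorem \ref{main}(2).

The other choice of normal composes $(\zeta,\eta)$ with $\tau$ and gives the same curves. If $S$ came from a monopole, the construction returns its spectral curve and the inverted one. This establishes the bijection.

The remaining statements follow from Lemma \ref{generic}. The surface depends smoothly on the monopole, and the correspondence commutes with rotations. The group $O(3)$ acts with finite stabilisers on monopoles with smooth curve. So the surfaces up to similarity are parametrised by a connected orbifold of dimension $8-3=5$.
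\end{proof}

\noindent{\bf Remark:} A mirror plane of a triply periodic minimal surface meets it orthogonally, so the reflection preserves each side. A surface with three mutually perpendicular mirror planes is therefore central. This applies to Schoen's genus $4$ surfaces I-WP, H$'$-T and S$'$-S$''$ \cite{Sch70,Kar89}, which can thus be deformed into one another through embedded triply periodic minimal surfaces. The octahedral rotations of I-WP preserve its curve up to the sign of $\eta$, so the tetrahedral subgroup preserves the curve itself. Hence I-WP corresponds to the tetrahedral monopole of \cite{HMM95}.

\section{Discussion}

For a smooth curve of charge three, Hitchin's two transcendental constraints are the two classical problems for a periodic minimal surface. The Ercolani-Sinha constraints close the periods, and \textbf{H3} asks for embeddedness. The criterion involves only three abelian integrals, and for cyclic curves it becomes a condition on integers. In return, Donaldson's theorem solves both problems for all central surfaces of genus $4$.

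The real Jacobian and its subset of definite bundles, which comes from Hitchin's Hermitian form \cite{Hit83}, were studied for every charge by Bielawski \cite{Bie07}. In our argument the sign of $\vartheta$ takes the place of that form. What is special to charge three is Lemma \ref{fold}. For genus $g$ one expects the fold of the real theta divisor to have dimension $g-2$, and for $g=4$ it is the curve itself. In higher charge the map $p\mapsto p-\tau p$ still exists, but its image no longer separates the torus of flow lines. We have no criterion for \textbf{H3} in that case.

We have also left aside singular curves, such as that of the axially symmetric monopole. By Lemma \ref{generic} the corresponding monopoles are limits of those treated here, and it would be interesting to identify the limits of their minimal surfaces. Finally, Theorem \ref{family} says nothing about surfaces of genus $4$ that are not central.

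\appendix

\section{Theta Functions}

We prove Lemma \ref{realtheta}. By the Appell-Humbert theorem \cite[Ch.~2, 3]{BL04}, the pull-back of $\Theta$ is the divisor of an entire function $\vartheta_0$, unique up to a constant factor, such that
$$\vartheta_0(z+\gamma)=\varepsilon(\gamma)\exp\Bigl(\pi H(z,\gamma)+\frac\pi2H(\gamma,\gamma)\Bigr)\vartheta_0(z),\qquad\gamma\in\Pi .$$
Here $H$ is a Hermitian form, linear in its first argument, $|\varepsilon|=1$, and
$$\varepsilon(\gamma+\gamma')=\varepsilon(\gamma)\varepsilon(\gamma')(-1)^{\gamma\cdot\gamma'} .$$
The pair $(H,\varepsilon)$ is determined by $\Theta$.

By Serre duality $\Theta=-\Theta$. Since $\tau$ preserves effective divisors and fibres, $\Theta$ is also invariant under conjugation. Apply the uniqueness statements to $\vartheta_0(-z)$ and $\overline{\vartheta_0(\bar z)}$. We find that both are multiples of $\vartheta_0$, that $H$ is real on $\RR^4$, and that $\varepsilon(\bar\gamma)=\varepsilon(\gamma)=\pm1$. Having a double zero at the origin, $\vartheta_0$ is even, and we may scale it to be real on $\RR^4$.

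By \eqref{halves}, every element of $\Lambda$ is $\gamma+\bar\gamma$ for some $\gamma\in\Pi_0$, and
$$\varepsilon(\gamma+\bar\gamma)=\varepsilon(\gamma)^2(-1)^{\gamma\cdot\bar\gamma}=1 .$$
Let $B$ be the complex bilinear form that agrees with $H$ on $\RR^4$. Then $H(z,\gamma)=B(z,\gamma)$ for real $\gamma$, so $\vartheta(z)=e^{-\pi B(z,z)/2}\,\vartheta_0(z)$ is periodic under $\Lambda$. It is even and real on $\RR^4$, as required.

\section{Proof of Lemma \ref{lattice}}

Put $c=\chi^{1/3}(b^2+4)^{1/6}$ and $\xi=c\mu$. Since $b/\sqrt{b^2+4}=1-2u$, we have
$$\nu^2=c^6R(\mu),\qquad R(\mu)=\mu^6+2(1-2u)\mu^3+1 .$$
We use the coordinates $(-ct,\,c^2y_3/2)$ on $\RR^2$, in which $\Omega=(\mu,1)\,d\mu/\sqrt{R(\mu)}$. The substitution $\mu\mapsto1/\mu$ shows that
$$I_\pm:=\int_0^\infty\frac{d\mu}{\sqrt{R(\pm\mu)}}=\int_0^\infty\frac{\mu\,d\mu}{\sqrt{R(\pm\mu)}} .$$
With $s=\mu^3$ we have $R(\mu)=(1+s)^2-4us$. Expanding in $u$ and evaluating the beta integrals gives
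$$I_+=\frac13\sum_{j\ge0}\binom{2j}{j}u^j\,\frac{\Gamma(j+\frac13)\Gamma(j+\frac23)}{(2j)!}=\frac{2\pi}{3\sqrt3}\,f(u),\qquad I_-=\frac{2\pi}{3\sqrt3}\,f(1-u).$$

On each of the six rays $\arg\mu=j\pi/3$ the polynomial $R$ is positive. Let $v_j$ be the integral of $\Omega$ outwards along the $j$th ray, taken with the positive square root. Then
\begin{align*}
v_0&=I_+(1,1),& v_2&=I_+(\rho^2,\rho),& v_4&=I_+(\rho,\rho^2),\\
v_3&=I_-(1,-1),& v_5&=I_-(\rho^2,-\rho),& v_1&=I_-(\rho,-\rho^2).
\end{align*}
Each sector between adjacent rays contains exactly one zero of $R$, so its preimage in $\cC'$ is a disc. The twelve lifts of the rays are therefore the edges of a cell decomposition of $\cC'$, whose vertices are $\infty_\pm$ and the two points over $\mu=0$. The edges from one of the latter points have integrals $v_j$, and those from the other have integrals $-v_j$. Hence $\Pi'$ consists of the sums $\sum n_jv_j$ with $n_j\in\ZZ$ and $\sum n_j=0$.

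Such a sum equals $(\bar aI_++\bar a'I_-,\ aI_+-a'I_-)$, where
$$a=n_0+n_2\rho+n_4\rho^2,\qquad a'=n_3+n_5\rho+n_1\rho^2 .$$
It is real exactly when $a$ and $a'$ are, that is, when $n_2=n_4$ and $n_1=n_5$. In that case $\sum n_j=a+a'+3(n_1+n_2)$. Therefore
$$\Lambda'=\{av_0+a'v_3:\ a,a'\in\ZZ,\ a+a'\equiv0 \bmod 3\},$$
and the map $(j,k)\mapsto(j+k)v_0+(2k-j)v_3$ is an isomorphism $\ZZ^2\to\Lambda'$.

This isomorphism takes $(1,0)$ to $v_0-v_3=\boldsymbol v$. By the first equation of \eqref{label} it takes $(m,n)$ to $(2(m+n)I_+,\,0)$. The third equation of \eqref{label} says that $c=|m+n|I_+$, so in the original coordinates this vector is $\pm(2,0)$.

\end{document}
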